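# The inhomogeneous circular law for arbitrary entry laws: dense profiles and symmetric bands

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, almost surely, the asymptotic eigenvalue distribution of a random matrix with independent centred entries and a variance profile. The entries need only uniformly integrable second moments, and may have atoms. The profile may be any dense profile, with no positivity or irreducibility, or any symmetric band profile of width $\gg\log^4 n$. In particular, the circular law holds for periodic $\pm1$ band matrices of polylogarithmic width, in every dimension.

## 1. Introduction

Let $X=(\sqrt{S_{ij}}\,\xi_{ij})_{i,j\le n}$. Here $S=S_n$ is deterministic and nonnegative, and the $\xi_{ij}$ are independent complex variables with mean $0$ and variance $1$. Let $\mu_X$ be the empirical eigenvalue distribution of $X$.

### Known results

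Aljadeff, Renfrew and Stern [ARS] proved that $\mu_X$ converges almost surely when $S_{ij}=g_{c_ic_j}^2/n$ has a fixed number of blocks, every $g_{cd}$ is positive, and the $\xi_{ij}$ are i.i.d. with finite fourth moment. The strongest later results known to me restrict either the entry law or the profile.

- **Smooth entries.** Han and Song [HS] treat every profile with $\max S_{ij}\to0$ and $\sum S_{ij}=O(n)$. They assume a Dini condition on the concentration function of the entries, which excludes every law with an atom. They show that their theorem can fail for laws with atoms.
- **Dense profiles.** Cook, Hachem, Najim and Renfrew [CHNR] allow atoms and prove convergence in probability. They need $S_{ij}\le K/n$, a finite $(4+\varepsilon)$-th moment, and an admissibility condition, verified for example under robust irreducibility. Alt, Erdős and Krüger [AEK] prove a local law for $S_{ij}\asymp1/n$ and entries with densities.
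- **Bands with atoms.** Han [Ha2] proves the circular law for the periodic block-tridiagonal model with full i.i.d. real subgaussian blocks of size $\gg\log n$. He notes that the method does not extend to Bernoulli scalar bands or to general profiles. Scalar bands with atoms are known at polynomial width [Ha1].

### The limiting measure

Write $|S|=\sum S_{ij}$, and $S(E)=\sum_{(i,j)\in E}S_{ij}$ for a set $E$ of entries. A *flow* is a nonnegative matrix $P$ that vanishes where $S$ does and has row sums $x_i\le1$ and column sums $y_i\le1$. It is a *circulation* if $x=y$.

For $t>0$ put $\chi(x)=x\log x+(1-x)\log\frac t{1-x}$ and $\psi(x)=x+(1-x)\log(1-x)$. Define
$$F(P)=\sum_{i,j}P_{ij}\log\frac{S_{ij}}{eP_{ij}}+\sum_i\chi(x_i)=n\log t+\sum_{i,j}P_{ij}\log\frac{S_{ij}x_i}{tP_{ij}}-\sum_i\psi(x_i).\tag{1}$$
Let $\Phi_S(t)$ be the maximum of $F$ over circulations. The function $\psi$ is convex and $0\le\psi(x)\le x^2$. Hence $F$ is concave and
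$$n\log t\le\Phi_S(t)\le n\log t+|S|/t.\tag{2}$$
Also $\Phi_S$ is convex and nondecreasing in $\log t$. Therefore
$$\mu_S=\frac1{4\pi n}\Delta\,\Phi_S(|z|^2)$$
is a rotation-invariant probability measure. By (2), these measures are tight when $|S|=O(n)$.

Section 2 shows that $\mu_S$ is the measure defined by the self-consistent equations of [ARS, CHNR], which is the Brown measure used in [HS]. If $S$ is doubly stochastic, the log-sum inequality in (1) shows that $P=(1-t)_+S$ is optimal. Then $\Phi_S(t)=n(t-1)$ for $t\le1$, and $\mu_S$ is the circular law.

### The new result

Call a profile *$(K,W)$-local* if its entries are at most $K/W$, and $[n]$ splits into at most $Kn/W$ *cells* of size at most $W$ so that each block row and each block column has at most $K$ nonzero blocks.

**Theorem 1.** *Assume the following.*

- **(A1)** *The variables $|\xi_{ij}|^2$, over all $n,i,j$, are uniformly integrable.*
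- **(A2)** *There are integers $W=W_n\le n$ such that for every $\delta>0$ there is $K$ with this property: for all large $n$, $S$ becomes $(K,W)$-local after entries of total sum at most $\delta n$ are set to zero.*

*Assume also that either*

- **(D)** *$W_n=n$, or*
- **(B)** *$S$ is symmetric and $W_n/\log^4n\to\infty$.*

*Then, under any coupling of the matrices, almost surely $\int f\,d\mu_X-\int f\,d\mu_S\to0$ for all bounded continuous $f$.*

Condition (A1) holds for copies of any one variable of finite variance. Case (D) contains **every** profile with $S_{ij}\le K/n$, and more generally every profile for which the numbers $nS_{ij}$ are uniformly integrable. It removes the admissibility and moment hypotheses of [CHNR], and gives almost sure convergence. Neither case needs the smoothness assumed in [HS].

**Corollary 2 (block model).** *In the model of [ARS], with block proportions $\alpha_c>0$, allow any $g_{cd}\ge0$ and assume only finite variance. Then $\mu_X$ converges almost surely to $\frac1{4\pi}\Delta\varphi(|z|^2)$, where*
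$$\varphi(t)=\max_f\Big\{\sum_{c,d}f_{cd}\log\frac{\alpha_c\alpha_dg_{cd}^2}{ef_{cd}}+\sum_c\alpha_c\,\chi(m_c/\alpha_c)\Big\}$$
*and $f\ge0$ satisfies $m_c:=\sum_df_{cd}=\sum_df_{dc}\le\alpha_c$.*

Indeed, by concavity an optimal circulation can be taken constant on blocks, and the resulting maximum is continuous in $\alpha$.

**Corollary 3 (bands).** *Index $X$ by a discrete torus of fixed dimension $D$ with $n$ sites. Let $S$ be symmetric and stochastic, with*
$$S_{ij}\le Cw^{-D}(1+|i-j|/w)^{-D-c},\qquad w^D\le n,\qquad w^D/\log^4n\to\infty,$$
*for fixed $c,C>0$. Under (A1), $\mu_X$ converges almost surely to the circular law.*

For the proof, take $W=\lfloor w\rfloor^D$ and use boxes as cells.

**Sharpness.** In (D), the bound $K/n$ cannot be relaxed to $O(\log n/n)$. In (B), symmetry cannot simply be dropped. One example, in the spirit of [HS, Remark 1.7], shows both.

Take $L=\lceil\log W\rceil$ cells of size $W$, so $n=LW$. Put variance $1/W$ on all entries from cell $l$ to cell $l+1$, for $l<L$. From cell $L$ to cell $1$, put variance $1/W$ on a perfect matching only.

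Then $S$ is diagonally similar to $W^{-1/L}$ times a doubly stochastic matrix. Diagonal similarity does not change $F$ on circulations, so $\mu_S$ tends to the uniform law on the disc of radius $e^{-1/2}$. But suppose $\mathbb P(\xi_{ij}=0)=1/2$. The matrix $X^L$ is block diagonal, and each block has the matching layer as a factor. So at least $(1/2-o(1))n$ eigenvalues vanish with high probability.

I do not claim that $\log^4n$ is optimal. For the block-tridiagonal model with real subgaussian entries, the threshold in [Ha2] is lower.

### Method and credits

We compare $|\det(z-X)|^2$ with its mean, as [HS] do. With atoms the determinant can vanish, and their concentration argument for its logarithm is unavailable. We instead split most of the entries into quasirandom pieces and proceed in three steps.

1. Jensen's formula on the circle $|z|^2=t$ shows that the other entries cannot lower the averaged potential.
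2. Revealing the pieces produces a minor of the right size that omits few rows and columns (Section 4).
3. Small reservoirs of unrevealed entries absorb the omitted rows and columns. This uses a determinant bound that is uniform over all deterministic shifts (Section 3).

The use of the regularity lemma for such matrices goes back to Cook [C]. Reservoirs come from the absorption method in extremal combinatorics. Lemma 9 is a planar form of an inequality of Kesten [K]. Lemma 10 adapts the comparison with a sparse row from [KKS, HKS] and the distance argument of [RV]. The link between the permanent, Gurvits' inequality and the self-consistent equations is in [HS]. Section 2 rederives it because we also need stability under deletion of entries.

**Notation.** $M_{A,B}$ is a submatrix, $M_A=M_{A,A}$, and scalars stand for multiples of the identity. If $x$ has independent centred entries with variances $s_{ij}$, then distinct multilinear monomials in $x$ are orthogonal. Hence
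$$\mathbb E|\det(M+x)|^2=\sum_{|A|=|B|}|\det M_{A^c,B^c}|^2\operatorname{per}s_{A,B}.\tag{3}$$
In particular $\mathbb E|\det(z-X)|^2=\operatorname{per}(|z|^2+S)$, and similarly for minors. Note that (A2) gives $|S|=O(n)$.

## 2. The deterministic problem

For $t,\eta>0$ the self-consistent equations are
$$a_i=\frac{q_i}{t+p_iq_i},\qquad \hat a_i=\frac{p_i}{t+p_iq_i},\qquad p=\eta+S\hat a,\qquad q=\eta+S^{T}a.$$
They have a unique positive solution [HRS]. It gives the diagonal of the Hermitized resolvent of the free model, in which the $\xi_{ij}$ are replaced by free circular elements. Put
$$\Lambda_S(\eta)=\sum_i\log(t+p_iq_i)-\sum_{i,j}a_iS_{ij}\hat a_j.$$
This expression is stationary in $(a,\hat a)$ at the solution, so $\Lambda_S'(\eta)=\sum_i(a_i+\hat a_i)$. Also $\Lambda_S(\eta)-2n\log\eta\to0$ as $\eta\to\infty$. Thus $\Lambda_S(\eta)$ is the regularized log-determinant of the free model.

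**Proposition 4.** *Fix $t>0$.*

*(a) For every $S$, $\lim_{\eta\downarrow0}\Lambda_S(\eta)=\Phi_S(t)$.*

*Under the hypotheses of Theorem 1, the following also hold.*

*(b) $\log\operatorname{per}(t+S)\le\Phi_S(t)+o(n)$.*

*(c) For every $\varepsilon>0$ there is $\delta_0>0$ such that, for large $n$,*
$$\log\operatorname{per}(t+S')\ge\Phi_S(t)-\varepsilon n$$
*whenever $S'$ is obtained from $S$ by setting to zero entries of total sum at most $\delta_0n$.*

We first show that an approximate circulation can be repaired.

**Lemma 5.** *Under the hypotheses of Theorem 1, for all $t,\varepsilon>0$ there is $\delta>0$ such that the following holds for large $n$. If $P$ is a flow with $\sum|x_i-y_i|\le\delta n$, and $S(E)\le\delta n$, then some circulation $P'$ vanishing on $E$ has $F(P')\ge F(P)-\varepsilon n$.*

*Proof.* Call a quantity *small* if it is at most $\omega(\delta)n$ for large $n$, where $\omega(\delta)\to0$ as $\delta\to0$, uniformly in $P$ and $E$.

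We may assume $F(P)\ge n\log t$, since otherwise $P'=0$ works. Then $\sum P_{ij}\log^+(P_{ij}/S_{ij})\le Cn$. So for every set $E'$ and every $L>1$,
$$P(E')\le L\,S(E')+Cn/\log L.$$
Thus sets of small $S$-mass have small $P$-mass.

Subtracting from $P$ a matrix $0\le D\le P$ of small mass lowers $F$ by a small amount. Indeed, $u\mapsto u\log(S_{ij}/eu)$ is subadditive. So the first sum in (1) drops by at most $|D|\log(|S|/e|D|)$, and $\chi$ is uniformly continuous. We may therefore assume that $P$ vanishes on $E$, and in case (B) also on its transpose, with $\sigma n:=\sum|x_i-y_i|$ still small.

In case (B), take $P'=(P+P^T)/2$. The difference $F(P^T)-F(P)=\sum(\chi(y_i)-\chi(x_i))$ is small in modulus, and $F$ is concave.

In case (D), subtract multiples of directed cycles and loops from $P$ until the remainder $D$ has acyclic support. Then $P'=P-D$ is a circulation. Number the vertices so that $D$ is strictly upper triangular. We have
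$$\sum_{i,j}D_{ij}\frac{j-i}n=\sum_i(y_i-x_i)\frac in\le\sigma n.$$
So the entries with $j-i>\sqrt\sigma\,n$ carry $D$-mass at most $\sqrt\sigma\,n$. The other entries above the diagonal number at most $\sqrt\sigma\,n^2$. By (A2) they have small $S$-mass, hence small $P$-mass. Thus $|D|$ is small. ∎

*Proof of Proposition 4.* (a) Put $P^*_{ij}=a_iS_{ij}\hat a_j$ and $w_i=p_iq_i/(t+p_iq_i)$. The row sums of $P^*$ are $x_i^*=w_i-\eta a_i$, its column sums are $y_i^*=w_i-\eta\hat a_i$, and $a_i\hat a_i=w_i(1-w_i)/t$.

For a circulation $P$, the log-sum inequality gives $\sum_jP_{ij}\log(P^*_{ij}/P_{ij})\le x_i\log(w_i/x_i)$. Hence
$$F(P)\le\sum_i\Big[\log\frac t{1-w_i}-x_i+(1-x_i)\log\frac{1-w_i}{1-x_i}\Big]\le\sum_i\big[\log(t+p_iq_i)-w_i\big]\le\Lambda_S(\eta).$$
So $\Phi_S(t)\le\Lambda_S(\eta)$. In the other direction, substitution gives
$$\sum_{i,j}P^*_{ij}\log\frac{S_{ij}}{eP^*_{ij}}+\sum_i\chi(w_i)=\Lambda_S(\eta)+\eta\sum_i(a_i\log a_i+\hat a_i\log\hat a_i).$$
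The left side is at most $Cn$, and $\Lambda_S(\eta)\ge n\log t$. So the last term lies between $-\eta n$ and $Cn$. Splitting the values $a_i,\hat a_i$ at $\eta^{-1/2}$ yields $\eta\sum(a_i+\hat a_i)\le Cn/\log(1/\eta)$ for small $\eta$. Consequently
$$\sum_i|x_i^*-y_i^*|\le\omega(\eta)n,\qquad F(P^*)\ge\Lambda_S(\eta)-\omega(\eta)n,\tag{4}$$
where $\omega(\eta)\to0$ depends only on $t$ and an upper bound for $|S|/n$. For fixed $n$, any limit point of $P^*$ as $\eta\to0$ is a circulation. This proves (a).

(b) Fix $\varepsilon>0$. By (4) and Lemma 5, there is $\eta>0$ such that, for large $n$, $\Lambda_{S^\circ}(\eta)\le\Phi_S(t)+\varepsilon n$ for every $S^\circ$ obtained from $S$ by deleting entries. Choose $S^\circ$ to be $(K,W)$-local, with $D=S-S^\circ$ satisfying $|D|\le\varepsilon\eta^2n$.

For $|A|=|B|=k$ we have $\operatorname{per}D_{A,B}\le|D|^k/k!\le\eta^{2k}e^{\varepsilon n}$. Let $G$ be circular complex Gaussian with profile $S^\circ$, and put $Y=\sqrt t-G$. By (3) and Cauchy–Binet,
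$$\operatorname{per}(t+S)=\sum_{A,B}\operatorname{per}D_{A,B}\operatorname{per}(t+S^\circ)_{A^c,B^c}\le e^{\varepsilon n}\,\mathbb E\det(\eta^2+YY^*).$$
The function $f=\log\det(\eta^2+YY^*)$ is $\sqrt n/\eta$-Lipschitz in Hilbert–Schmidt norm. Gaussian concentration gives $\log\mathbb Ee^f\le\mathbb Ef+O(n/W)$.

By [BBH, Theorem 2.8], the expected resolvent at $i\eta$ of a self-adjoint Gaussian matrix $H$ differs in norm from that of its free model by at most $\sigma^2v^2\eta^{-5}$. Here $\sigma^2=\|\mathbb E(H-\mathbb EH)^2\|$, and $v^2$ is the norm of the covariance matrix of the entries. For the Hermitization of $Y$ we have $\sigma^2v^2=O(1/W)$. Taking traces and integrating from $\eta$ to $\infty$ gives $\mathbb Ef=\Lambda_{S^\circ}(\eta)+O(n/W)$. This proves (b).

(c) The diagonal has $S$-mass $o(n)$. Apply Lemma 5 to an optimal circulation, with $E$ consisting of the deleted entries and the diagonal. Let $P'$ be the resulting circulation and $x'$ its row sums.

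Gurvits' inequality [G] states that, for nonnegative $T$ and doubly stochastic $Q$,
$$\log\operatorname{per}T\ge\sum_{i,j}\Big[Q_{ij}\log\frac{T_{ij}}{Q_{ij}}+(1-Q_{ij})\log(1-Q_{ij})\Big].$$
Take $T=t+S'$ and $Q=P'+\operatorname{diag}(1-x')$. Using $(1-u)\log(1-u)\ge-u$ off the diagonal, we get $\log\operatorname{per}(t+S')\ge F(P')$. ∎

## 3. Determinants with an arbitrary shift

A bipartite graph $H\subset V\times V'$ has *discrepancy* at most $\varepsilon$ if, for some $p\in[0,1]$,
$$\big||H\cap(A\times B)|-p|A||B|\big|\le\varepsilon|V||V'|\quad\text{for all }A\subset V,\ B\subset V'.$$
It is *$(d,\varepsilon)$-good* if, in addition, every vertex is adjacent to at least a fraction $d$ of the other side. Then $p\ge d-\varepsilon$.

**Sampling.** *If $H$ has discrepancy at most $\varepsilon$, then independent uniform $m$-subsets of $V$ and $V'$ induce a graph of discrepancy at most $2\varepsilon^{1/4}$, with the same $p$, with probability at least $1-e^{-c(\varepsilon)m}$ for large $m$.*

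To see this, consider the 4-cycle density of $1_H-p$. It is at most $4\varepsilon$. In the sample it has the same mean up to $O(1/m)$, and it has differences bounded by $O(1/m)$. So by Azuma's inequality it is at most $5\varepsilon$ with the stated probability. By Cauchy–Schwarz, its fourth root bounds the discrepancy.

**Proposition 6.** *For $d,\kappa\in(0,1)$ there are $\varepsilon,c,C>0$ such that the following holds for large $N$. Let $H\subset[N]^2$ be $(d,\varepsilon)$-good. Let $x$ have independent centred entries, zero off $H$, with $|x_{ij}|\le1$ and $\mathbb E|x_{ij}|^2\ge\kappa$ on $H$. Then for every $M\in\mathbb C^{N\times N}$,*
$$\mathbb P\big(|\det(M+x)|<e^{-CN}N^{N/2}\big)\le e^{-cN^{1/4}}.$$

There is no assumption on $\|M\|$. In this section $Y=M+x$, $\varepsilon$ is a sufficiently small constant, and $L$ is an integer with $N^{1/4}/2\le L\le\sqrt N$.

We use one small-ball bound. If row $i$ has $k\ge1$ neighbours $j$ with $|w_j|\ge r/c$, then
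$$\sup_a\mathbb P\big(|(xw)_i-a|\le r\big)\le\min(1-c,\ Ck^{-1/2}).\tag{5}$$
The first bound holds for any bounded variable whose variance is bounded below. The second is the Kolmogorov–Rogozin inequality, applied to the real or the imaginary parts.

**Lemma 7.** *With probability at least $1-e^{-cL}$, the matrix $Y$ has a minor of order at least $N-L$ and modulus at least $e^{-CN}N^{N/2}$.*

*Proof.* Let $\Pi$ be a fixed orthogonal projection on a set of columns, with $\sum_{j\sim i}\Pi_{jj}\ge s$. Let $x_i$ be the corresponding part of row $i$. For fixed $u$ we have $\mathbb E\|\Pi(u+x_i)\|^2\ge\kappa s$. Talagrand's convex concentration inequality gives
$$\mathbb P\big(\|\Pi(u+x_i)\|^2<\kappa s/4\big)\le Ce^{-cs}.\tag{6}$$

Choose layer sizes $m_1,m_2,\dots$ by repeatedly removing half of what remains of $N$, rounded down. Stop when at most $L$ remains, and let that be the last layer. Then $m_l\ge L/2$, $m_l\le3m_{l+1}$, and $\sum m_l\log(N/m_l)\le CN$.

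Partition the rows into layers $U_l$ and the columns into layers $U_l'$ of these sizes. By sampling and Hoeffding's inequality, we can do this so that each $(U_l,U_l')$ has discrepancy at most $\varepsilon'=2\varepsilon^{1/4}$, and every vertex has at least $dm_l/2$ neighbours in layer $l$ of the other side.

We repeatedly eliminate a nonsingular square submatrix and pass to the Schur complement. Each choice depends only on entries in eliminated rows or columns. So the remaining matrix is always a shift of unexposed entries of $x$. Put $\beta=d/12$. Layer $l$ starts with equally many remaining rows and columns, and is treated in two moves.

*First move.* Expose its remaining rows one at a time, restricted to its remaining columns. Let $\Pi$ project onto the orthogonal complement of the exposed rows. If $k>\beta m_l$ rows are unexposed, then $\operatorname{Tr}\Pi\ge k$. Since $0\le\Pi_{jj}\le1$, the discrepancy bound gives
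$$\sum_{i\text{ unexposed}}\ \sum_{j\sim i}\Pi_{jj}\ge pk^2-\varepsilon'm_l^2\ge pk^2/2.$$
Expose a row whose inner sum is at least $pk/2$. By (6), its squared distance from the span of the earlier rows is at least $cm_l$, except with probability $Ce^{-cm_l}$.

Stop when at most $\beta m_l$ rows remain. By Cauchy–Binet, the $b$ exposed rows contain a $b\times b$ minor of modulus at least $2^{-m_l}(cm_l)^{b/2}$. Eliminate it.

*Second move* (omitted in the last layer). At most $dm_{l+1}/4$ rows of $U_l$ remain. Expose them on the columns $U'_{l+1}$. At every step $\sum_{j\sim i}\Pi_{jj}\ge dm_{l+1}/4$. So (6) and Cauchy–Binet let us eliminate them all, with a minor of the same form as above. In the same way, eliminate the remaining columns of $U_l'$ using rows of $U_{l+1}$. This uses equally many rows and columns of layer $l+1$.

The product of the eliminated minors is, up to sign, a minor of $Y$. Its modulus is at least $e^{-CN}L^{-L}\prod_lm_l^{m_l/2}\ge e^{-C'N}N^{N/2}$. The total failure probability is at most $CNe^{-cL}$. ∎

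**Lemma 8.** *Fix $\beta>0$, and let $\varepsilon$ be small in terms of $d,\kappa,\beta$. Let $h\ge\max(N,\max|M_{ij}|)$. With probability at least $1-e^{-cN}$, every unit vector $v$ with $|(Yv)_i|\le h^{-20}$ for all but at most one $i$ has fewer than $\beta N$ coordinates of modulus below $h^{-10}$.*

*Proof.* Fix an exceptional row $i_0$, a column set $J$, a number $\tau$, and a family $\mathcal W$ of vectors supported on $J$. Suppose that for each $w\in\mathcal W$, at least $q$ rows satisfy $\mathbb P(|(Yw)_i|\le N\tau)\le\theta$. We claim that
$$\mathbb P\big(\exists w\in\mathcal W:\ |(Yw)_i|\le\tau\ \text{ for all }i\ne i_0\big)\le\sum_{k\le|J|}\binom Nk\theta^{\,q-|J|-1}.\tag{7}$$
Among the rows $i\neq i_0$, restricted to $J$, take a basis $I$ of their span with maximal volume. Each of these rows is a combination of the rows in $I$ with coefficients of modulus at most $1$.

Take a union bound over $I$, and expose the rows in $I$. Choose any $w\in\mathcal W$ satisfying the inequalities on $I$, if there is one. On the event in question, every row other than $i_0$ then has $|(Yw)_i|\le N\tau$. The unexposed rows are independent of $w$, and (7) follows.

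First suppose that $J=\{j:|v_j|\ge h^{-5}\}$ has at most $\alpha N$ elements. Then $w=v1_J$ satisfies the inequalities with $\tau=3h^{-3}$, and it has a coordinate of modulus at least $N^{-1/2}$. By (5) we may take $q=dN$ and $\theta=1-c$. For small $\alpha=\alpha(d,\kappa)$, the sum of (7) over $i_0$ and $J$ is at most $e^{-cN}$.

So we may assume that $v$ has at least $\alpha N$ coordinates of modulus at least $h^{-5}$. By the discrepancy bound, all but $\beta N/2$ rows have at least $d\alpha N/4$ neighbours among any such set of coordinates.

Now suppose that $J=\{j:|v_j|\ge h^{-10}\}$ has at most $(1-\beta)N$ elements. Apply (7) to the vectors supported on $J$ with at least $\alpha N$ coordinates of modulus at least $h^{-5}$. We may take $\tau=3h^{-8}$, $q=(1-\beta/2)N$ and $\theta=CN^{-1/2}$. The total probability is at most $N4^N(CN^{-1/2})^{\beta N/2-1}\le e^{-N}$. ∎

**Lemma 9.** *There are absolute constants $c_0,C_0>0$ with the following property. Let $Z_1,\dots,Z_m$, $m\ge2$, be independent complex variables with independent copies $Z_k'$. If $\pi_k:=\mathbb P(|Z_k-Z_k'|\le r)\le c_0$ for all $k$, then*
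$$\sup_a\mathbb P\Big(\Big|\sum_kZ_k-a\Big|\le r\Big)\le C_0m^{-3/2}\sum_k\pi_k.$$

*Proof.* Scale so that $r=1$. Let $\mathbb D$ be the unit disc, and let $\phi_k$ be the characteristic function of $Z_k$ on $\mathbb R^2$. By Esseen's inequality and AM–GM, the left side is at most $\frac Cm\sum_k\int_{\mathbb D}|\phi_k|^m$.

Fix $k$. The kernel $1_{\mathbb D/2}*1_{\mathbb D/2}$ is supported in $\mathbb D$. Its Fourier transform is nonnegative, and is bounded below on $2\mathbb D$. Hence $\int_{2\mathbb D}|\phi_k|^2\le C\pi_k$.

The function
$$\rho(\zeta)=\sqrt{1-|\phi_k(\zeta)|^2}=\sqrt2\,\big\|\sin\big(\langle\zeta,Z_k-Z_k'\rangle/2\big)\big\|_{L^2}$$
is continuous, even and subadditive. If $c_0$ is small, it reaches $1/2$ in $\mathbb D$. For $0<u\le1/6$ choose $\zeta_l\in\mathbb D$ with $\rho(\zeta_l)=3lu$, for $0\le l\le1/(6u)$.

The translates of $\mathbb D\cap\{\rho\le u\}$ by the $\zeta_l$ are disjoint. They lie in $2\mathbb D\cap\{\rho\le2/3\}$, which has area at most $C\pi_k$. So $\mathbb D\cap\{\rho\le u\}$ has area at most $Cu\pi_k$.

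Now use $|\phi_k|^m\le e^{-m\rho^2/2}$ where $\rho\le1/6$, and $|\phi_k|^m\le e^{-(m-2)/72}|\phi_k|^2$ elsewhere. This gives $\int_{\mathbb D}|\phi_k|^m\le Cm^{-1/2}\pi_k$. ∎

**Lemma 10.** *Let $h_0=\max(N,\max|M_{ij}|)$ and $h=3^Lh_0$. Then*
$$\mathbb P\big(s_{\min}(Y)\le h^{-30L}\big)\le2^{-L}+e^{-cN}.$$

*Proof.* For $0\le\ell\le L$, let $p_\ell$ be the supremum of $\mathbb P(s_{\min}(M'+x')\le h^{-30(L-\ell)})$. The supremum is over all $x'$ obtained from $x$ by deleting $\ell$ rows and $\ell$ columns, and all $M'$ with entries bounded by $3^\ell h_0$. The graphs involved are $(d/2,2\varepsilon)$-good. It suffices to prove $p_\ell\le p_{\ell+1}/2+e^{-cN}$ for $\ell<L$.

Write $Y=M'+x'$ and $\tau=h^{-30(L-\ell)}$. Fix an integer $m\ge\max(2,16C_0^2)$, and put $\beta=d/(8m)$. For each row $Y_i$, let $v^{(i)}$ be a unit vector annihilated by the other rows and depending only on them.

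Suppose $\|u^TY\|\le\tau$ for a unit vector $u$. Then $|u_i||Y_iv^{(i)}|\le\tau$ for every $i$. Outside the exceptional event of Lemma 8 for $Y^T$, at least half of the $|u_i|$ are at least $h^{-10}$. With $r=h^{10}\tau\le h^{-20}$, Markov's inequality gives
$$\mathbb P(s_{\min}(Y)\le\tau)\le2\max_i\mathbb P(|Y_iv^{(i)}|\le r)+e^{-cN}.\tag{8}$$

Fix $i$ and write $v=v^{(i)}$. Split the neighbours of $i$ into $m$ deterministic groups, each of size at least $dN/(4m)$. By Lemma 8, except with probability $e^{-cN}$, each group contains at least $dN/(8m)$ indices with $|v_j|\ge h^{-10}$.

Condition on the other rows, and assume this holds. By (5), Lemma 9 applies to the group sums $Z_k=\sum_{j\in\text{group }k}x_{ij}v_j$. Let $y^{(k)}$ be the difference of two independent copies of row $i$ of $x'$, restricted to group $k$. Averaging over the other rows, we obtain
$$\mathbb P(|Y_iv|\le r)\le\tfrac14\max_k\mathbb P(|y^{(k)}v|\le r)+e^{-cN}.\tag{9}$$

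Write $y=y^{(k)}$, and let $y_j$ be a coordinate of largest modulus. Except with probability $e^{-cN}$, we have $|y_j|\ge\sqrt\kappa$. Condition on such a $y$ and on column $j$ of $Y$. With a minus sign denoting deletion of an index, put
$$Y'=Y_{-i,-j}-Y_{-i,j}\,y_{-j}/y_j.$$
This is a shift of $x'_{-i,-j}$ by a matrix with entries at most $3^{\ell+1}h_0$. Moreover $Y'v_{-j}=-Y_{-i,j}\,(yv)/y_j$.

If $|yv|\le r$, then $|v_j|\le r/\sqrt\kappa+\sqrt N\|v_{-j}\|$, so $\|v_{-j}\|\ge1/(3\sqrt N)$. Hence $s_{\min}(Y')\le6hNr/\sqrt\kappa\le h^{30}\tau$. Therefore $\mathbb P(|yv|\le r)\le p_{\ell+1}+e^{-cN}$. Combine this with (8) and (9). ∎

*Proof of Proposition 6.* It remains to cancel the dependence on $h$. Take $L=\lfloor N^{1/4}\rfloor$ and $k=30L^2$.

Let $a$ denote the largest modulus of an entry of the current shift. While $a\ge2$ and fewer than $k$ pivots have been made, pivot at such an entry and condition on its row and column. The pivot has modulus at least $a/2\ge1$. The new shift has entries at most $a+(a+1)^2/(a-1)\le6a$.

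Now let $a$ be the final value, and put $b=\max(1,12^{-k}a)$. The product of the pivots has modulus at least $b^k$. Indeed, either $a<2$ and $b=1$, or there were $k$ pivots, each of modulus at least $b$.

The remaining graph has lost $O(\sqrt N)$ vertices and is $(d/2,2\varepsilon)$-good. Apply Lemmas 7 and 10 to the remaining matrix, for which $h\le3^LN12^kb$. The product of the $j$ largest singular values is at least the modulus of any minor of order $j$. So, with probability at least $1-e^{-cL}$,
$$|\det Y|\ge b^k\,h^{-30L^2}e^{-CN}N^{N/2}\ge(3^LN12^k)^{-k}e^{-CN}N^{N/2}.$$
Since $k\le30\sqrt N$, the first factor is at least $e^{-CN}$. ∎

## 4. Revealing a dense piece

We use the regularity lemma for digraphs [AS]. For each $\varepsilon>0$ there is $k_0$ such that every digraph on $m\ge k_0$ vertices has a partition $V_0,\dots,V_k$ with the following properties.

- $1/\varepsilon\le k\le k_0$, $|V_0|\le\varepsilon m$, and $|V_1|=\dots=|V_k|$.
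- All but $\varepsilon k^2$ ordered pairs $(V_a,V_b)$ with distinct $a,b\ge1$ are *regular*. This means that subsets of relative size at least $\varepsilon$ span an edge density within $\varepsilon$ of that of the pair.

Keeping only the edges in regular pairs of density at least $d$ deletes at most $(4\varepsilon+d)m^2$ edges.

A *$\kappa$-array on $H\subset[W]^2$* is a matrix $x$ with independent centred entries, zero off $H$, such that $|x_{ij}|^2\le1/(\kappa W)$ and $\mathbb E|x_{ij}|^2\ge\kappa/W$ on $H$.

A *determinantal polynomial* in $y\in\mathbb C^{W\times W}$ is defined as follows. Take any square matrix. Give some of its rows distinct labels from $[W]$, and likewise some of its columns. Add $y_{ij}$ at the position labelled $(i,j)$, and let $Q(y)$ be the determinant. Write $Q^{A,B}$ for the minor with the rows labelled by $A$ and the columns labelled by $B$ deleted. It is zero if one of these labels is absent.

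**Averaging.** Suppose that $T(x,\omega)\ge0$, $b(\omega)\ge0$, and $\mathbb P_x(T(x,\omega)<b(\omega))\le p$ for every $\omega$. For any measure $\nu$ with $\int b\,d\nu<\infty$, Markov's inequality applied to $\int b\,1_{\{T<b\}}\,d\nu$ gives
$$\mathbb P_x\Big(\int T\,d\nu<\tfrac12\int b\,d\nu\Big)\le2p.\tag{10}$$

**Lemma 11.** *Fix $\kappa,\eta,\varepsilon>0$. Let $x$ be a $\kappa$-array on a subset of a rectangle $U\times U'\subset[W]^2$. Let $G$ be independent of $x$, with i.i.d. circular Gaussian entries of variance $\eta^2/W$ on the rectangle and zeros elsewhere. There is $c=c(\kappa,\eta,\varepsilon)>0$ such that, for large $W$ and every determinantal polynomial $Q$,*
$$\mathbb P_x\big(\mathbb E_G|Q(x+G)|^2<e^{-\varepsilon W}\,\mathbb E|Q(x+G)|^2\big)\le e^{-cW}.$$

*Proof.* By Fatou's lemma, the estimate passes to coefficientwise limits of polynomials. If the matrix defining $Q$ is invertible, then for $y$ supported on the rectangle, $Q(y)$ is a multiple of $\det(1+Ry)$ with $R$ supported on $U'\times U$. The latter polynomial ignores entries outside the rectangle. So we may extend $G$ to all of $[W]^2$. Approximating $R$ by invertible matrices, we reduce to $Q(y)=\det(M+y)$ with $M\in\mathbb C^{W\times W}$.

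Put $\tau=\varepsilon\eta/8$, $v=\eta^2/W$ and $f(y)=\log\det(\tau^2+(M+y)(M+y)^*)$. Consider a minor of $M+x$ that omits $k$ rows and columns. By (3), its squared modulus has coefficient $k!v^k$ in $\mathbb E_G|Q(x+G)|^2$. By Cauchy–Binet and (3), its coefficient in $\mathbb E_Ge^{f(x+G)}$ is
$$\sum_l\binom kl^2\tau^{2l}(k-l)!\,v^{k-l}\le k!\,v^k\sum_l\frac{(k\tau^2/v)^l}{(l!)^2}\le k!\,v^ke^{2\tau W/\eta}.$$
Jensen's inequality therefore gives
$$\log\mathbb E_G|Q(x+G)|^2\ge\mathbb E_Gf(x+G)-\varepsilon W/4.\tag{11}$$

The following estimates are uniform in $M$. The function $f$ is $1/\tau$-Lipschitz in trace norm, so changing one row of $x$ changes it by $O(1)$. By McDiarmid's inequality, $\mathbb E_Gf(x+G)\ge\mathbb Ef(x+G)-\varepsilon W/4$ with probability at least $1-e^{-cW}$.

Let $g$ have independent Gaussian entries with the same real covariance matrices as those of $x$. Write $f$ as $\log|\det(\mathsf H-i\tau)|$, where $\mathsf H$ is the Hermitization of $M+y$. This shows that its third derivatives in any one entry are $O(\tau^{-3})$. Replacing the entries one at a time gives $\mathbb Ef(x+G)=\mathbb Ef(g+G)+O(\sqrt W)$.

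Finally, $f$ is $\sqrt W/\tau$-Lipschitz in Hilbert–Schmidt norm. Gaussian concentration and (3) give
$$\mathbb Ef(g+G)+O(1)\ge\log\mathbb Ee^{f(g+G)}\ge\log\mathbb E|Q(g+G)|^2=\log\mathbb E|Q(x+G)|^2.$$
Insert these estimates in (11). ∎

**Proposition 12.** *For $\kappa,\delta\in(0,1)$ there is $c>0$ such that, for large $W$, every $H\subset[W]^2$ has a subset $H'$ with $|H\setminus H'|\le\delta W^2$ and the following property. For every $\kappa$-array $x$ on $H'$ and every determinantal polynomial $Q$, with probability at least $1-e^{-cW}$,*
$$\sum_{|A|=|B|\le\delta W}|Q^{A,B}(x)|^2\ge e^{-\delta W}\,\mathbb E|Q(x)|^2.$$

*Proof.* Apply the regularity lemma to $H$ with $\varepsilon=\delta/20$. Let $\widehat H$ be the union of the rectangles $V_a\times V_b$ over the regular pairs of density at least $\delta/2$. Put $H'=H\cap\widehat H$. We also regard $\widehat H$ as a 0–1 matrix.

Put $\eta^2=\kappa\delta^2/48$, and let $G$ be Gaussian with variance $\eta^2/W$ on $\widehat H$. By (3),
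$$T:=\mathbb E_G|Q(x+G)|^2=\sum_\ell T_\ell,\qquad T_\ell=\Big(\frac{\eta^2}W\Big)^{\ell}\sum_{|A|=|B|=\ell}|Q^{A,B}(x)|^2\operatorname{per}\widehat H_{A,B}.$$
Reveal $x$ on one rectangle at a time. At each step apply Lemma 11 and (10), averaging over the unrevealed entries and the Gaussians on the other rectangles. There are boundedly many rectangles, so
$$\mathbb P\big(T<e^{-\delta W/8}\,\mathbb ET\big)\le e^{-cW}.\tag{12}$$

We now show that large $\ell$ contribute little. Write $s_{ij}=\mathbb E|x_{ij}|^2$, and let $|A|=|B|=\ell>\delta W/2$. We claim that
$$\sum_{i\in A,\,j\in B}s_{ij}\operatorname{per}\widehat H_{A-i,B-j}\ge\frac{\kappa\delta^2}{16}\operatorname{per}\widehat H_{A,B}.\tag{13}$$
Call a rectangle $V_a\times V_b$ of $\widehat H$ *thick* if $|A\cap V_a|\ge\varepsilon|V_a|$ and $|B\cap V_b|\ge\varepsilon|V_b|$. Every perfect matching of $\widehat H_{A,B}$ has at least $\ell-2\varepsilon W\ge\delta W/4$ edges in thick rectangles. So the sum of $\operatorname{per}\widehat H_{A-i,B-j}$, over the $(i,j)\in A\times B$ that lie in thick rectangles, is at least $(\delta W/4)\operatorname{per}\widehat H_{A,B}$.

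The summand is constant on each rectangle. By regularity, at least a fraction $\delta/4$ of these positions in each thick rectangle lie in $H'$, where $s_{ij}\ge\kappa/W$. This proves (13).

Next, $Q^{A+i,B+j}=\pm\partial_{ij}Q^{A,B}$, and $Q^{A,B}$ has degree at most $W$. Orthogonality of monomials gives
$$\sum_{i\notin A,\,j\notin B}s_{ij}\,\mathbb E|Q^{A+i,B+j}(x)|^2\le W\,\mathbb E|Q^{A,B}(x)|^2.$$
Together with (13), this shows $\mathbb ET_\ell\le\frac13\mathbb ET_{\ell-1}$ for $\ell>\delta W/2$. Hence $\sum_{\ell>\delta W}\mathbb ET_\ell\le e^{-\delta W/2}\,\mathbb ET$ for large $W$.

By Markov's inequality and (12), $\sum_{\ell\le\delta W}T_\ell\ge e^{-\delta W}\mathbb ET$ with probability at least $1-e^{-cW}$. To finish, note that $\mathbb ET\ge\mathbb ET_0=\mathbb E|Q(x)|^2$ and $(\eta^2/W)^\ell\operatorname{per}\widehat H_{A,B}\le1$. ∎

## 5. Proof of Theorem 1

Put $u_n(z)=\frac1n\log|\det(z-X)|^2$ and $\varphi_n(z)=\frac1n\Phi_S(|z|^2)$. Fix $t>0$, and let $\operatorname{Av}$ denote the average over the circle $|z|^2=t$. The main claim is that
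$$\liminf_n\operatorname{Av}(u_n-\varphi_n)\ge0\quad\text{almost surely}.\tag{14}$$

Fix $\varepsilon\in(0,1/2)$, and take $\delta_0$ from Proposition 4(c). Further constants are chosen in the order $K,\theta,T,\kappa,\varepsilon_1,\gamma,\delta$. To *discard* an entry means only that we will not use its randomness. The matrix $X$ is never changed.

### Step 1: bounded entries

Discard entries of total variance at most $\delta_0n/2$, leaving a $(K,W)$-local profile. In case (B) keep it symmetric. In case (D) use a single cell. There are at most $K^2n/W$ nonzero blocks. So discarding $O(\theta W^2)$ entries from each block costs total variance $O(K^3\theta n)$. Choose $\theta$ much smaller than $\delta_0/K^3$.

Discard the entries with $S_{ij}<\theta/W$. By (A1), choose $T\ge\theta^{-1/2}$ so that every $\xi_{ij}$, conditioned on $|\xi_{ij}|\le T$, has variance at least $1-\varepsilon$.

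Let $\mathcal H=\{(i,j):|\xi_{ij}|>T\}$. Let $\mathcal G_n$ be the event that every block contains at most $2\theta W^2$ elements of $\mathcal H$. By Hoeffding's inequality and Borel–Cantelli, $\mathcal G_n$ holds for all large $n$, almost surely.

Until the end of Step 5, condition on a value of $\mathcal H$ for which $\mathcal G_n$ holds. The entries remain independent. Discard $\mathcal H$, and in case (B) also its transpose. On each remaining entry, $x_{ij}=X_{ij}-\mathbb E[X_{ij}\mid\mathcal H]$ satisfies
$$|x_{ij}|^2\le\frac1{\kappa W},\qquad\mathbb E|x_{ij}|^2\ge(1-\varepsilon)S_{ij}\ge\frac\kappa W$$
for some $\kappa=\kappa(K,\theta,T)\in(0,1)$. We regard the remaining entries as the edges of a digraph.

### Step 2: pieces and reservoirs

Choose $\varepsilon_1$ much smaller than $\theta$, and so small that Proposition 6, with variance bound $\kappa^2$, applies to $(\theta/4,4\varepsilon_1^{1/4})$-good graphs.

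Consider each unordered pair of cells, possibly equal, and the edges between them. If there are fewer than $\theta W^2$ such edges, discard them. Otherwise apply the regularity lemma, with parameter $\varepsilon_1$, to the digraph they form on the union of the two cells. Keep only the regular pairs of density at least $\theta$.

From each kept pair $e=(V_a,V_b)$, remove the vertices of relative degree below $\theta-\varepsilon_1$. This removes at most a fraction $\varepsilon_1$ of each side. We call the remaining graph $H_e\subset V_e\times V_e'$ a *piece*.

The pieces are edge-disjoint, and their sides have sizes between $c_1W$ and $W$. Each cell meets $O(1)$ pieces, so there are $O(n/W)$ pieces in all. These constants do not depend on $\gamma$ or $\delta$.

Call a piece *active* if it lies on a directed cycle of kept pairs within its own regular partition. In case (B) every piece is active, since it forms a 2-cycle with its transpose. In case (D) there is only one partition, so an edge of an inactive piece lies on no directed cycle of kept edges.

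Choose one simple cycle through each active piece, and put $\rho=\lfloor\gamma W\rfloor$. Treat these cycles in turn. At each part $V_a$ on the current cycle, with incoming piece $e'$ and outgoing piece $e$, select $\rho$ unused vertices of $V'_{e'}\cap V_e$. Only $O(\gamma W)$ vertices of each cell are ever used. So for small $\gamma$, at least $(1-3\varepsilon_1)|V_a|$ vertices are available.

Each piece $e$ on the cycle thus receives a pair of sets $R\subset V_e$ and $R'\subset V_e'$, which we call a *reservoir*. By sampling and Hoeffding's inequality, the selection can be made so that, for every reservoir:

- $H_e$ has discrepancy at most $3\varepsilon_1^{1/4}$ on $R\times R'$;
- every vertex of $V_e$ has at least $\theta\rho/2$ neighbours in $R'$, and every vertex of $V_e'$ has at least $\theta\rho/2$ neighbours in $R$.

The row sets of the reservoirs partition a set $R_*$ with $|R_*|=O(\gamma n)$. Because we used cycles, their column sets partition the same set. Put $I=[n]\setminus R_*$.

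For each active piece, label its rows and its columns by elements of $[W]$. Apply Proposition 12 to $H_e\cap I^2$, obtaining $H_e'$. Let $S'$ be the restriction of $S$ to $\bigcup_eH_e'$.

Restoring the inactive pieces would not change $\operatorname{per}(t+S')$, since their edges lie on no cycle. All other discarded entries have total variance at most $\delta_0n$, once $\gamma$ and $\delta$ are small. Also $\operatorname{per}(t+S')=t^{|R_*|}\operatorname{per}(t+S'_I)$. So Proposition 4(c) gives, for small $\gamma$,
$$\log\operatorname{per}(t+S_I')\ge\Phi_S(t)-2\varepsilon n.\tag{15}$$

### Step 3: the discarded entries

Let $\mathcal F$ be generated by $\mathcal H$ and the entries of $X_I$ outside $\bigcup_eH_e'$. Then $X_I=B+\sum_ex_e$, where $B$ is $\mathcal F$-measurable and the $x_e$ are conditionally independent $\kappa$-arrays on the $H_e'$. Put
$$Z(z)=\mathbb E\big[|\det(z-X_I)|^2\,\big|\,\mathcal F\big].$$
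Keeping only the principal minors in (3), we get
$$Z(z)\ge(1-\varepsilon)^n\sum_{A\subset I}|\det(z-B_{I\setminus A})|^2\operatorname{per}S_A'.$$

For every matrix $B$, Jensen's formula gives $\operatorname{Av}\log|\det(z-B_{I\setminus A})|^2\ge|I\setminus A|\log t$. Apply concavity of the logarithm with the probability weights $t^{|I\setminus A|}\operatorname{per}S_A'/\operatorname{per}(t+S_I')$. Using (15), we obtain
$$\operatorname{Av}\log Z\ge\log\operatorname{per}(t+S'_I)-2\varepsilon n\ge\Phi_S(t)-4\varepsilon n.\tag{16}$$

### Step 4: revealing the pieces

Fix $z$ on the circle, and number the active pieces. A *$k$-pattern* is a family $(A_e,A_e')_{e\le k}$ of disjoint row sets $A_e\subset V_e\cap I$ and disjoint column sets $A_e'\subset V_e'\cap I$, with $|A_e|=|A_e'|\le\delta W$. Write $A$ and $A'$ for the two unions. Define
$$Z_k=\sum_{k\text{-patterns}}\mathbb E\big[|\det(z-X)_{I\setminus A,\,I\setminus A'}|^2\,\big|\,\mathcal F,x_1,\dots,x_k\big].$$
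Thus $Z_0=Z(z)$.

Each minor in $Z_{k-1}$ is a determinantal polynomial in $-x_k$. Apply Proposition 12, and use (10) to sum over the $(k-1)$-patterns and average over the later pieces. This gives $Z_k\ge\frac12e^{-\delta W}Z_{k-1}$, except with conditional probability $2e^{-cW}$.

There are $O(n/W)$ pieces and at most $\exp(O(n\delta\log(1/\delta)))$ final patterns. So for small $\delta$, except with probability $O(ne^{-cW})$, some final pattern satisfies
$$|\det(z-X)_{I\setminus A,\,I\setminus A'}|^2\ge e^{-\varepsilon n}Z(z).\tag{17}$$
Choose the first such pattern in a fixed order. This choice depends only on $\mathcal H$ and $X_I$.

### Step 5: absorption

For each active piece $e$, enlarge one of its reservoirs $(R,R')$ to $(R\cup A_e,R'\cup A_e')$. Leave the other reservoirs unchanged. We obtain square submatrices of orders $N\in[\rho,2\rho]$. Their row sets partition the rows missing from (17), and their column sets partition the missing columns.

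On each square, consider the edges of its piece that lie outside $I^2$. If $\delta$ is small compared with $\gamma\varepsilon_1$, they form a $(\theta/4,4\varepsilon_1^{1/4})$-good graph. The corresponding entries are independent of $X_I$.

We may assume $Z(z)>0$, since otherwise (18) below is trivial. Add the squares to the minor in (17), one at a time. Each addition multiplies the determinant, up to sign, by that of a Schur complement. This complement has the form $M-x$, where $x$ is supported on the good graph and $M$ depends only on other entries.

Apply Proposition 6 after scaling by $\sqrt{\kappa W}$. Except with probability $e^{-c\rho^{1/4}}$, the squared modulus of the factor is at least
$$e^{-2CN}\big(N/(\kappa W)\big)^N\ge(c\gamma)^N,$$
where $c$ does not depend on $\gamma$. The orders $N$ sum to $O(\gamma n)$. So for small $\gamma$, the product of these bounds is at least $e^{-\varepsilon n}$.

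Since $W/\log^4n\to\infty$, all failure probabilities together are at most $n^{-10}$ for large $n$. The bounds are uniform in $z$ and $\mathcal H$. Thus, for every $z$ on the circle,
$$\mathbb P\big(\mathcal G_n\text{ and }|\det(z-X)|^2<e^{-2\varepsilon n}Z(z)\big)\le n^{-10}.\tag{18}$$

### Step 6: conclusion

Put $\Xi=\prod_i(1+\sum_j|X_{ij}|^2)$, so that $\mathbb E\,\Xi\le e^{|S|}$. By Hadamard's inequality, every minor of $z-X$ has squared modulus at most $(2+2|z|^2)^n\,\Xi$. Apply Markov's inequality and Borel–Cantelli to $\Xi$ and to $\mathbb E[\Xi\mid\mathcal F]$. Almost surely, for large $n$ and all $z$,
$$\max\big(u_n(z),\tfrac1n\log Z(z)\big)\le C+\log(2+2|z|^2).\tag{19}$$
The negative part of $u_n$ is bounded in $L^2$ of the circle. This is because the negative part of $\log|z-\lambda|$ is bounded there in $L^2$, uniformly in $\lambda\in\mathbb C$.

By (18), Fubini, Markov and Borel–Cantelli, the following holds almost surely for large $n$. We have $u_n\ge\frac1n\log Z-2\varepsilon$ outside a subset of the circle of normalized measure at most $n^{-5}$. By the two bounds just noted, this subset changes the comparison of averages by $o(1)$. So (16) gives $\liminf\operatorname{Av}(u_n-\varphi_n)\ge-6\varepsilon$. This proves (14).

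For the upper bound, (3) and Proposition 4(b) give $\mathbb E\operatorname{Av}e^{n(u_n-\varphi_n)}\le e^{o(n)}$. By Markov and Borel–Cantelli, the same bound holds almost surely without the expectation. Jensen's inequality then yields
$$\operatorname{Av}(u_n-\varphi_n)_+\le\tfrac1n\log\big(1+\operatorname{Av}e^{n(u_n-\varphi_n)}\big)\to0.$$
With (14), this shows that $\operatorname{Av}|u_n-\varphi_n|\to0$ almost surely, for each $t$. By Fubini, almost surely this holds for almost every $t$.

By (2), (19) and $\operatorname{Av}u_n\ge\log t$, these averages are at most $C(1+|\log t|)$ on bounded sets of $t$, for large $n$. (For small $t$, we bound $\varphi_n$ above by monotonicity.) Dominated convergence gives $u_n-\varphi_n\to0$ in $L^1_{\rm loc}(\mathbb C)$.

Taking Laplacians, $\int f\,d\mu_X-\int f\,d\mu_S\to0$ for all smooth compactly supported $f$. The measures $\mu_S$ are tight and all the measures have mass one, so this extends to all bounded continuous $f$. ∎
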